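\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[No layering transitions for disordered SOS wetting]
{Absence of Layering Transitions in the Two-Dimensional Solid-on-Solid Wetting Model with Quenched Disorder}
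\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Solid-On-Solid interface above a hard wall that attracts it with strength $h+\alpha\omega_x-\lambda(\alpha)$ at the site $x$, where $(\omega_x)$ is an i.i.d.\ field. Without disorder and at low temperature, the localized phase contains infinitely many first-order layering transitions. Choi showed that disorder preserves the wetting point and the leading asymptotics of the free energy, and asked whether the quenched free energy is differentiable at the layering points.

We prove that disorder leaves no phase transition of any finite order in the localized phase. For every temperature, every $\alpha>0$ and every non-degenerate disorder law with finite exponential moments, the quenched free energy is infinitely differentiable on $(h_c,\infty)$. At every point of this interval there is a unique Gibbs state of sublinear growth, and its correlations decay exponentially. In particular, at low temperature the wetting point is the only point at which the free energy fails to be smooth.

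The proofs of exponential decay for the planar random-field Ising model rely on the spins being two-valued. We replace that input by a dichotomy for the crossings of the set where one height function lies above another.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Wetting and layering in the SOS model}

The Solid-On-Solid (SOS) model describes an interface as an integer-valued function on $\Z^2$, with an energy equal to the sum of its absolute gradients. A hard wall pushes the interface away for entropic reasons, and a reward $h$ for each contact pulls it back. Contacts have positive density when $h$ exceeds a wetting point $h_w(\beta)$ \cite{Chalker}.

At low temperature the localized phase has a rich structure. The interface is rigid at an integer height, and this height increases by unit jumps as $h$ decreases to $h_w(\beta)$. After the work of Alexander, Dunlop and Miracle-Sol\'e \cite{ADM}, Lacoin \cite{L1,L2} identified $h_w(\beta)$ and proved that each jump is a first-order phase transition. These \emph{layering transitions} form an infinite sequence accumulating at the wetting point.

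\subsection{Disorder and first-order transitions}

Imry and Ma \cite{IM} predicted that quenched disorder rounds first-order transitions in two dimensions. Aizenman and Wehr \cite{AW} proved this for a large class of bounded spin systems. Their theorem excludes a jump in the density conjugate to the disorder. It does not say whether the transition disappears or turns into a critical point.

This second question is harder. For the random-field Ising model with a Gaussian field it was settled by Ding and Xia \cite{DX} and by Aizenman, Harel and Peled \cite{AHP}, who proved exponential decay of correlations, following a power-law bound of Aizenman and Peled \cite{AP}. For general bounded spin systems with Gaussian disorder, Dario, Harel and Peled \cite{DHP} bounded the averaged effect of the boundary of a box of side $L$ by a negative power of $\log\log L$. Recent work includes uniqueness for the disordered hard-core model \cite{ACHP} and the rounding length of the random-bond Potts model \cite{SS}.

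\subsection{Previous results and our contribution}

Choi \cite{Choi} studied SOS wetting with i.i.d.\ contact rewards at low temperature. With the annealed normalization, the quenched critical point equals $h_w(\beta)$. Moreover, the quenched free energy has the same piecewise affine leading asymptotics as the homogeneous one, so the corners associated with layering remain visible at leading order. In \cite[Subsection~2.5]{Choi} it is asked whether the quenched free energy is nevertheless differentiable there, and what the Gibbs states in the crossover regions are. It is also pointed out that \cite{AW} does not apply, because the heights are unbounded.

We prove that the free energy is $C^\infty$ on the whole localized phase. Throughout this phase there is a unique Gibbs state of sublinear growth, with exponentially decaying correlations. Thus the layering transitions neither persist nor turn into critical points. The result holds at every temperature and every positive disorder strength, and the disorder may have atoms. For one-dimensional pinning models, the corresponding theorem is due to Giacomin and Toninelli \cite{GT}; see also \cite{GZ,GLZ}. There the homogeneous model is already smooth in the localized phase. Here smoothness is caused by the disorder.

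The argument of \cite{DX,AHP} does not carry over, even to bounded heights. It uses the fact that a circuit on which two ordered Ising configurations differ carries the two extremal boundary conditions. With three or more heights this is false. Our main contribution is an argument that does not need this property.

\subsection{Organization of the paper}

Section~\ref{s:model} defines the model, states the main result and outlines the proof. Section~\ref{s:prelim} collects the tools. Section~\ref{s:core} is the core of the paper: it proves that the boundary influence decays when the heights are bounded by a ceiling. Section~\ref{s:end} removes the ceiling and completes the proof. Appendix~\ref{a:height} proves the basic height estimate, and Appendix~\ref{a:gauss} proves two lemmas on Gaussian product measures.

\section{Model and main result}\label{s:model}

\subsection{The SOS model}

Distances are measured in the supremum norm $|\cdot|$. We write $B_r(z)=\{x\in\Z^2:|x-z|\le r\}$ and $B_r=B_r(0)$. For a finite set $\Lambda$, let $\partial\Lambda$ be the set of sites outside $\Lambda$ with a nearest neighbor in $\Lambda$. Given a boundary condition $\psi$ on $\partial\Lambda$, we extend each $\phi\in\Z^\Lambda$ by $\psi$ and set
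\[
\cH^\psi_\Lambda(\phi)=\sum_{\{x,y\}}|\phi_x-\phi_y|,
\]
where the sum runs over the nearest-neighbor edges meeting $\Lambda$. For $\beta>0$, the unconstrained partition function and free energy are
\[
\mathcal Z_{\Lambda,\beta}=\sum_{\phi\in\Z^\Lambda}e^{-\beta\cH^0_\Lambda(\phi)},
\qquad
F(\beta)=\lim_{N\to\infty}\frac{\log\mathcal Z_{B_N,\beta}}{|B_N|}.
\]

\subsection{The disordered wetting model}

Let $(\omega_x)_{x\in\Z^2}$ be i.i.d.\ under $\P$. We assume that
\begin{equation}\label{e:ass}
\E\omega_0=0,\qquad \Var(\omega_0)>0,\qquad
\lambda(\alpha):=\log\E e^{\alpha\omega_0}<\infty\quad\text{for all }\alpha\in\R.
\end{equation}
Set $h_x=h+\alpha\omega_x-\lambda(\alpha)$. For $\psi\ge0$ and $\phi\in\Z_+^\Lambda$, define
\[
\mu^\psi_\Lambda(\phi)=\frac1{Z^\psi_\Lambda}
\exp\Big\{-\beta\cH^\psi_\Lambda(\phi)+\sum_{x\in\Lambda}h_x\one_{\{\phi_x=0\}}\Big\}.
\]
By \cite[Proposition~2.1]{Choi}, the quenched free energy
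\[
F(\beta,\alpha,h)=\lim_{N\to\infty}\frac{\E\log Z^0_{B_N}}{|B_N|}
\]
exists, is convex and non-decreasing in $h$, and is at least $F(\beta)$. We set
\[
\overline F(h)=F(\beta,\alpha,h)-F(\beta),
\qquad
h_c=h_c(\beta,\alpha)=\inf\{h:\overline F(h)>0\}.
\]
The following results describe the low-temperature picture. They are not used in the proof of our main theorem.

\begin{theoremA}[From \cite{L1,L2,Choi}]\label{t:known}
There is $\beta_0$ such that the following holds for $\beta>\beta_0$, with $h_w(\beta)=-\log(1-e^{-4\beta})$.
\begin{enumerate}
\item The function $h\mapsto F(\beta,0,h)$ is not differentiable at the points of a sequence that decreases to $h_w(\beta)$.
\item For every $\alpha\ge0$ we have $h_c(\beta,\alpha)=h_w(\beta)$, and $\overline F(h_w(\beta)+u)\asymp u^3$ as $u\to0+$.
\end{enumerate}
\end{theoremA}

A \emph{Gibbs state} is a probability measure on $\Z_+^{\Z^2}$ whose conditional laws on finite sets are the measures $\mu^\psi_\Lambda$. We call it \emph{sublinear} if $N^{-2}\sum_{x\in\partial B_N}\phi_x\to0$ in probability. Every Gibbs state with bounded mean height is sublinear.

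\subsection{Main result}

\begin{theorem}\label{t:main}
Let $\beta>0$ and $\alpha>0$, and assume \eqref{e:ass}. The following holds for every $h>h_c$, with constants $c,C>0$ that are uniform on compact subsets of $(h_c,\infty)$.
\begin{enumerate}
\item Almost surely there is exactly one sublinear Gibbs state $\mu_h$. If $|f|\le1$ and $f$ depends only on the heights in $B_{N/4}$, then
\begin{equation}\label{e:mix}
\E\sup_\psi\big|\mu^\psi_{B_N}(f)-\mu_h(f)\big|\le Ce^{-cN},
\end{equation}
where the supremum is over all $\psi$ with $\sum_{x\in\partial B_N}\psi_x\le cN^2$.
\item If $|f|,|f'|\le1$ depend only on the heights in finite sets $S$ and $S'$ respectively, then
\begin{equation}\label{e:cov}
\E\big|\mu_h(ff')-\mu_h(f)\mu_h(f')\big|\le C|S|e^{-c\dist(S,S')}.
\end{equation}
\item For every bounded local function $f$, the map $h\mapsto\E\mu_h(f)$ is $C^\infty$ on $(h_c,\infty)$. The free energy is $C^\infty$ on $(h_c,\infty)$, and $\partial_hF(\beta,\alpha,h)=\E\mu_h(\phi_0=0)$.
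\end{enumerate}
\end{theorem}

The free energy is constant for $h<h_c$. Hence Theorems~\ref{t:known} and~\ref{t:main} determine its singular set at low temperature.

\begin{corollary}
For $\beta>\beta_0$ and every $\alpha>0$, the function $h\mapsto F(\beta,\alpha,h)$ fails to be $C^\infty$ at exactly one point, namely $-\log(1-e^{-4\beta})$.
\end{corollary}

\subsection{Proof strategy and technical difficulties}

Impose a ceiling at height $M$, so that there is a maximal and a minimal boundary condition. Let $m(r)$ measure the mean difference between the contact probabilities that they produce at the center of $B_r$, and set $\tau(r)=rm(r)$. A block argument gives exponential decay once $\tau$ is small at one large scale.

Let $G$ be the difference of the two log-partition functions. As the disorder in the middle of the box varies, $G$ fluctuates by at least a constant times $\tau$. A surface tension estimate shows that it fluctuates by at most a constant times $\tau$. These bounds have the same order, and one of them must be improved by a large factor.

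At a scale $\ell$, we shift the environments of the upper and the lower surface by $K/\ell$ in opposite directions, pushing the surfaces towards each other. We then look at the set where the upper surface is still strictly above the lower one. There are two cases.

If this set contains long paths with high probability, those paths form a cheap cut for the original pair of surfaces. This improves the upper bound by a factor of order $K$ (Lemma~\ref{l:arm}).

Otherwise, by planar duality, the opposite order holds along long paths with positive probability. We glue these paths into a circuit (Lemma~\ref{l:bridge}). The relevant events are not monotone in the disorder, so the FKG inequality is unavailable for this step. Instead we realize the events in different environments and pass to the upper and lower envelopes of these environments, which we show to have bounded relative entropy.

The circuit implies that an arbitrary change of the disorder inside it affects $G$ no more than a statistically mild change in the surrounding annulus. Consequently $G$ cannot be approximately additive at this scale. Each such scale adds a fixed amount to the variance of $G$, and this improves the lower bound (Lemma~\ref{l:gain}).

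A separate difficulty is that the disorder acts only at height zero. We show that $\overline F(h)>0$ forces every long path to contain a positive density of sites of bounded height. This makes all constants independent of $M$.

\subsection{Further questions}

We do not prove analyticity, and we say nothing about Gibbs states of linear or faster growth. Our constants are poor, so the proof does not determine the width of the crossovers that replace the layering transitions. At $h=h_w+u$ and low temperature, the effective random field between two layers should have strength of order $u^2$. The length scale found in \cite{DW,SS} then suggests a width $\exp\{-u^{-8/3+o(1)}\}$, but this is only a guess. Finally, the proof uses planarity in an essential way.

\section{Preliminaries}\label{s:prelim}

From now on $h$ ranges over a fixed compact subinterval of $(h_c,\infty)$. Unless stated otherwise, constants depend only on this interval, on $\beta$ and $\alpha$, and on the law of $\omega_0$. They never depend on the ceiling.

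\subsection{Gaussian coordinates and monotonicity}

Using quantiles, we write $h_x=g(\xi_x)$, where the $\xi_x$ are independent standard Gaussian variables and $g$ is non-increasing and non-constant. A \emph{field} is any $\zeta\in\R^{\Z^2}$. We write $\mu^\psi_{\Lambda,\zeta}$ and $Z^\psi_\Lambda(\zeta)$ for the model with rewards $g(\zeta_x)$. The letter $\xi$ is reserved for the Gaussian field.

The model \emph{with ceiling $M$} is obtained by conditioning on $\phi\le M$, with $\psi\le M$. In that model the superscripts $+$ and $-$ stand for $\psi\equiv M$ and $\psi\equiv0$.

The FKG and Holley inequalities apply; see \cite{GHM}. All these measures are positively associated, and they increase stochastically with $\psi$, with $\zeta$ and with $M\le\infty$. This remains true if each height is restricted to an interval.

\subsection{Percolation of pairs}

A \emph{pair} consists of independent configurations $\phi\sim\mu^\psi_{\Lambda,\zeta}$ and $\phi'\sim\mu^{\psi'}_{\Lambda,\zeta'}$, with the same ceiling or with none, together with independent exponential variables $E_e$ of mean one. For $e=\{x,y\}$ set
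\[
\Delta_e(\phi,\phi')=2\beta\big(\min\{\phi_x,\phi_y\}-\max\{\phi'_x,\phi'_y\}\big)_+.
\]
The edge $e$ is \emph{open} if $E_e<\Delta_e(\phi,\phi')$, and \emph{reverse-open} if $E_e<\Delta_e(\phi',\phi)$. We write $S\conn S'$ if an open path joins $S$ to $S'$. Note that $\phi>\phi'$ along an open path. The law of a pair is denoted by $\bP$. With a ceiling, the \emph{extremal pair} on $\Lambda$ has boundary conditions $(+,-)$, and its law is $\bP_{\Lambda;\zeta,\zeta'}$.

An event is \emph{increasing} if it is preserved by raising $\phi$, lowering $\phi'$ and opening edges. Monotonicity and the Markov property give the following facts.
\begin{itemize}
\item[(P1)] Increasing events are positively correlated, and so are decreasing events.
\item[(P2)] The probability of an increasing event increases with $\zeta$ and decreases with $\zeta'$.
\item[(P3)] With a ceiling, consider an increasing event determined by the heights in $\Lambda'\subset\Lambda$ and the edges meeting $\Lambda'$. Its conditional probability given the heights outside $\Lambda'$ is at most its probability for the extremal pair on $\Lambda'$.
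\end{itemize}

The next lemma is the cluster swap of \cite{vdB,Sheffield}. A \emph{cluster} is a connected component of the graph formed by the edges that are open or reverse-open.

\begin{lemma}[Cluster signs]\label{l:swap}
Condition on $\phi\vee\phi'$, on $\phi\wedge\phi'$ and on the set of edges that are open or reverse-open. The sign of $\phi-\phi'$ is constant on each cluster, and it is determined on the clusters meeting $\partial\Lambda$. The signs of the other clusters on which $\phi\neq\phi'$ are independent. Such a sign is positive with probability $1/2$ if $\zeta=\zeta'$ on the cluster, and with probability at most $1/2$ if $\zeta\le\zeta'$ on it.
\end{lemma}

\begin{proof}
Write $|a-b|=\sum_k|\one_{\{a\ge k\}}-\one_{\{b\ge k\}}|$. Checking each level separately gives
\[
\beta\cH(\phi)+\beta\cH(\phi')=\beta\cH(\phi\vee\phi')+\beta\cH(\phi\wedge\phi')+\sum_e\Delta_e(\phi\vee\phi',\phi\wedge\phi'),
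\]
where the last sum is over the edges whose endpoints have opposite signs. Hence an edge that is neither open nor reverse-open has the same weight whether the signs at its endpoints agree or not. The signs of the clusters therefore enter the joint weight only through the rewards. A site with $\phi\wedge\phi'=0<\phi\vee\phi'$ contributes $e^{g(\zeta'_x)}$ if its sign is positive and $e^{g(\zeta_x)}$ if it is negative. The claim follows since $g$ is non-increasing.
\end{proof}

\subsection{Height estimates}

For a constant $\kappa$, call a box $B=B_r(z)$ contained in the domain \emph{low} if $\sum_{\partial B}\phi\le\kappa r^2$. Call it a \emph{defect} if it is low and $\sum_B\phi>\kappa r^3/100$. The following proposition is the only place where $h>h_c$ is used. It is proved in Appendix~\ref{a:height}.

\begin{proposition}[Defects are rare]\label{p:defect}
There are $\kappa\in(0,1)$, $c>0$ and $r_0\ge40$ such that, for every box $B$ of radius $r\ge r_0$, the variable $p_B:=\sup_\psi\mu^\psi_{B,\xi}(B\text{ is a defect})$ satisfies $\E p_B\le e^{-cr^2}$.
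\end{proposition}

By monotonicity, $p_B$ also bounds the probability of a defect under a ceiling, and for every field $\zeta\le\xi$.

\begin{lemma}[Descent]\label{l:descent}
If $r\ge r_0$ and $B_r(z)$ is low and not a defect, then every $y\in B_{r/2}(z)$ is the center of a low box with radius in $[r/4,r/2-1]$. Consequently, if $B_r(y)$ is low, $r\ge r_1\ge r_0$, and no $B_{r'}(y)$ with $r_1\le r'\le r$ is a defect, then $\phi_y\le r_1^3$.
\end{lemma}

\begin{proof}
The sets $\partial B_{r'}(y)$ with $r/4\le r'\le r/2-1$ are disjoint subsets of $B_r(z)$, and there are at least $r/5$ of them. On one of them the heights sum to at most $\kappa r^2/20\le\kappa r'^2$. For the second claim, iterate until the radius lies in $[r_1,4r_1)$, and use that the last box is not a defect.
\end{proof}

Tile $\Z^2$ by squares of side $\rho$, called \emph{$\rho$-blocks}. A block is \emph{marked} if it contains the center of a defect of radius at least $\log\rho$. We fix $C_0$ such that at most $e^{C_0n}$ connected families of $n$ blocks contain a given block.

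\begin{lemma}[Marked blocks]\label{l:marked}
Let $\gamma>0$ and let $\rho$ be large enough in terms of $\gamma$. For any $n$ given $\rho$-blocks, the probability that at least $k$ of them are marked is bounded by a random variable of mean at most $e^{n-\gamma k}$. This variable does not depend on the domain, the boundary condition, the ceiling or the field $\zeta\le\xi$.
\end{lemma}

\begin{proof}
Choose one defect for each marked block. Go through these defects by decreasing radius, and keep each one that is at distance at least $2$ from those already kept. Every center is within distance $2r_i+1$ of the center of a kept defect of radius $r_i$. Hence $k\le C\sum_i(1+r_i/\rho)^2$. For large $\rho$ this gives $\gamma k\le\frac c2\sum_ir_i^2$, with $c$ as in Proposition~\ref{p:defect}.

By the Markov property, the probability in question is at most $e^{-\gamma k}\sum\prod_ie^{cr_i^2/2}p_{B_i}$. Here the sum is over the families of disjoint boxes of radius at least $\log\rho$ centered in the given blocks. The variables $p_{B_i}$ of one family are independent. The mean is therefore at most
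\[
e^{-\gamma k}\Big(1+\sum_{r\ge\log\rho}e^{-cr^2/2}\Big)^{n\rho^2}\le e^{n-\gamma k}.\qedhere
\]
\end{proof}

\begin{corollary}\label{c:paths}
There are $H\in\Z_+$ and $c>0$ such that the following holds for large $M$ and $r\ge M^{3/2}$. Consider a measure with ceiling $M$ and field $\zeta\le\xi$ on a domain containing $B_{4r}(z)\setminus B_r(z)$. Let $\mathcal G$ be the event that every path from outside $B_{3r}(z)$ to $B_{2r}(z)$ contains at least $cr$ sites of $B_{3r}(z)\setminus B_{2r}(z)$ with $\phi\le H$. Then the probability of $\mathcal G^c$ is bounded by a random variable $p$ with $\E p\le e^{-cr}$.
\end{corollary}

\begin{proof}
Take $\gamma=2(C_0+2)$, fix $\rho\ge e^{r_0}$ as in Lemma~\ref{l:marked}, and set $H=\lceil\log^3\rho\rceil$. A crossing path meets every block of some connected family of $n=\lfloor r/(2\rho)\rfloor$ blocks contained in $B_{3r}(z)\setminus B_{2r}(z)$. Except on an event of mean probability at most $Cr^2e^{-n}$, every such family has at least $n/2$ unmarked blocks. For $y$ in an unmarked block, the box $B_r(y)$ lies in the domain, and it is low because $(8r+4)M\le\kappa r^2$. Lemma~\ref{l:descent} gives $\phi_y\le H$.
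\end{proof}

The constant $H$ is now fixed.

\subsection{Surface tension and boundary influence}

In this subsection all measures have a ceiling $M\ge H$. For finite sets $S\subset U$, with $S$ not adjacent to $\partial U$, define the \emph{surface tension}
\[
T(S,U;\zeta,\zeta')=-\log\bP_{U\setminus S;\zeta,\zeta'}(S\nconn\partial U),
\qquad T(S,U)=T(S,U;\xi,\xi).
\]
For equal fields this is the analogue of the quantity used in \cite{AP,AHP}. It depends only on the fields in $U\setminus S$. By (P3), it increases when $S$ grows or $U$ shrinks.

\begin{lemma}[Comparison]\label{l:comp}
Let $\mu$ and $\mu'$ have fields $\zeta$ and $\zeta'$, and let $\Phi\ge0$. Assume one of the following.
\begin{itemize}
\item[(a)] Both domains contain $U$, we have $\zeta\le\zeta'$ on $U$, and $\Phi$ depends only on the heights in $S$.
\item[(b)] Both measures live on $\Lambda\supset U$ with the same boundary condition on $\partial\Lambda$, we have $\zeta\le\zeta'$ on $\Lambda\setminus S$, and $\Phi$ depends only on the heights in $\Lambda\setminus U$. On $S$, each measure may have an arbitrary field or fixed heights.
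\end{itemize}
Set $T=T(S,U;\zeta,\zeta')$. Then $\mu(\Phi)\le e^T\mu'(\Phi)$ if $\Phi$ is increasing, and $\mu'(\Phi)\le e^T\mu(\Phi)$ if $\Phi$ is decreasing.
\end{lemma}

\begin{proof}
Take a pair with marginals $\mu,\mu'$ and let $\mathcal N=\{S\nconn\partial U\}$. Since $\Phi$ does not depend on the heights in $U\setminus S$, (P3) gives
\[
\bE[\Phi(\phi)\one_{\mathcal N}]\ge e^{-T}\mu(\Phi),
\qquad
\bE[\Phi(\phi')\one_{\mathcal N}]\ge e^{-T}\mu'(\Phi).
\]
Condition on both configurations outside $U$ in case (a), and on $S$ in case (b). Apply Lemma~\ref{l:swap} in the remaining domain. The event $\mathcal N$ is determined by the data conditioned on in that lemma. On $\mathcal N$, the clusters meeting the support of $\Phi$ have independent signs, each positive with probability at most $1/2$. Hence $\phi$ is conditionally dominated by $\phi'$ on this support. For increasing $\Phi$ we get $\bE[\Phi(\phi)\one_{\mathcal N}]\le\mu'(\Phi)$. For decreasing $\Phi$ we get $\bE[\Phi(\phi')\one_{\mathcal N}]\le\mu(\Phi)$.
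\end{proof}

Define the bounded function
\[
G_\Lambda(\zeta)=\log Z^+_\Lambda(\zeta)-\log Z^-_\Lambda(\zeta).
\]
Let $I^\Lambda_x(\zeta)$ be the value of $\mu^-_{\Lambda,\zeta}(\phi_x=0)-\mu^+_{\Lambda,\zeta}(\phi_x=0)$ when the reward at $x$ is replaced by $0$. It is nonnegative, decreases with $\Lambda$, and does not depend on $\zeta_x$. Set
\[
m(r)=\E I_0^{B_r}(\xi),\qquad\tau(r)=r\,m(r).
\]
Since $m\le1$ is non-increasing,
\begin{equation}\label{e:triv}
\tau(r)\le r,\qquad \tau(r')\le\frac{r'}r\,\tau(r)\quad\text{for }r\le r'.
\end{equation}

\begin{lemma}\label{l:G}
\begin{itemize}
\item[(a)] If $\zeta$ and $\zeta'$ differ only on $S$, then $|G_\Lambda(\zeta)-G_\Lambda(\zeta')|\le T(S,\Lambda;\zeta,\zeta)$.
\item[(b)] If $S\subset U\subset\Lambda$, the set $U$ is not adjacent to $\partial\Lambda$, and $\zeta\le\zeta'$ outside $S$, then
\[
G_\Lambda(\zeta)\le G_\Lambda(\zeta')+T(S,U;\zeta,\zeta').
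\]
\item[(c)] If $x\in\Lambda$ and $\zeta=\xi+v$ for a deterministic field $v$ with values in $[-1,1]$, then
\[
c\,\E\,\bP_{\Lambda;\zeta,\zeta}(x\conn\partial\Lambda,\ \phi'_x\le H)\le\E I^\Lambda_x(\zeta)\le C\,\E[\xi_xG_\Lambda(\zeta)].
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose first that $\zeta\ge\zeta'$. Then $\Phi=\exp\sum_{x\in S}(g(\zeta_x)-g(\zeta'_x))\one_{\{\phi_x=0\}}$ is increasing, and
\[
G_\Lambda(\zeta)-G_\Lambda(\zeta')=\log\mu^+_{\Lambda,\zeta'}(\Phi)-\log\mu^-_{\Lambda,\zeta'}(\Phi).
\]
This lies between $0$ and $T(S,\Lambda;\zeta,\zeta)$ by monotonicity and Lemma~\ref{l:comp}(a). In general, compare $\zeta\vee\zeta'$ with $\zeta\wedge\zeta'$.

(b) We have $e^{G_\Lambda(\zeta)}=\mu^-_{\Lambda,\zeta}(\Phi)$ with $\Phi=e^{\beta(\cH^-_\Lambda-\cH^+_\Lambda)}$. This is an increasing function of the heights adjacent to $\partial\Lambda$. Apply Lemma~\ref{l:comp}(b).

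(c) Fix the field away from $x$. Let $q^\pm$ be the contact probabilities at $x$ when the reward there is $0$, so that $I^\Lambda_x=q^--q^+$. With reward $s$, the difference of the contact probabilities is
\[
D(s)=\frac{e^sI^\Lambda_x}{(1-q^-+q^-e^s)(1-q^++q^+e^s)},
\qquad\text{so}\qquad
e^{-|s|}I^\Lambda_x\le D(s)\le e^{|s|}I^\Lambda_x.
\]
The derivative of $G_\Lambda$ in $s$ is $-D(s)$. If $\tilde\xi_x$ is an independent copy of $\xi_x$, the conditional covariance of $\xi_x$ and $G_\Lambda(\zeta)$ is therefore at least
\[
\frac{I^\Lambda_x}2\,\E\Big[|\xi_x-\tilde\xi_x|\,\Big|\int_{g(\xi_x+v_x)}^{g(\tilde\xi_x+v_x)}e^{-|s|}\,ds\Big|\Big].
\]
The expectation is positive because $g$ is non-constant, and it is continuous in $(v_x,h)$. This proves the second inequality.

For the first, Lemma~\ref{l:swap} gives $D(s)=\bP(x\conn\partial\Lambda,\phi'_x=0)$. Lowering $\phi'_x$ from a value at most $H$ to $0$ preserves the event $\{x\conn\partial\Lambda\}$, and it changes the weight by a factor of at most $e^{4\beta H+|s|}$. Hence $\bP(x\conn\partial\Lambda,\phi'_x\le H)\le Ce^{2|s|}I_x^\Lambda$. Finally, $\E e^{2|g(\xi_x+v_x)|}\le C$ by \eqref{e:ass} and the Cauchy--Schwarz inequality.
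\end{proof}

\subsection{Two lemmas on Gaussian measures}

Both lemmas are proved in Appendix~\ref{a:gauss}. Densities and $L^2$ norms refer to the standard Gaussian measure. The first lemma is our substitute for the FKG inequality in the disorder.

\begin{lemma}[Envelopes]\label{l:env}
Let $V$ be finite and let $\mathcal D_1,\dots,\mathcal D_n\subset\R^V$ have Gaussian measure at least $\delta$. There are random vectors $\zeta^i\in\mathcal D_i$, $1\le i\le n$, on one probability space such that their coordinatewise maximum and minimum have densities bounded by a constant depending only on $n$ and $\delta$.
\end{lemma}

The second lemma is a multiscale version of the variance argument of \cite{AW}. Let $w_0$ be a power of two, let $Q_0=[0,w_0)^2\cap\Z^2$, and let $f:\R^{Q_0}\to\R$ be bounded and measurable. Assume that
\begin{equation}\label{e:chaos}
\E[\xi_xf(\xi)]\ge a>0\qquad\text{for all }x\in Q_0.
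\end{equation}
For a dyadic subsquare $Q$ of $Q_0$, let $f_Q$ be obtained from $f$ by integrating out the coordinates outside $Q$.

A power of two $w\in[16,w_0]$ is \emph{$R$-saturated} if the following holds for every dyadic square $Q$ of side $w$. There are a dyadic square $D\subset Q$ of side $w/16$ and probability measures $\pi^\pm$ on $\R^{Q\setminus D}$, with densities of $L^2$ norm at most $R$, such that
\begin{equation}\label{e:sat}
\int f_Q(\cdot,\zeta)\,d\pi^-\le\int f_Q(\cdot,\zeta')\,d\pi^++Rwa
\qquad\text{for all }\zeta,\zeta'\in\R^D.
\end{equation}

\begin{lemma}[Variance gain]\label{l:gain}
For all $A,R\ge1$ there is $n_*(A,R)$ such that, if at least $n_*(A,R)$ scales are $R$-saturated, then $\Var f>(Aw_0a)^2$.
\end{lemma}

\section{Decay of the boundary influence under a ceiling}\label{s:core}

Throughout this section the ceiling $M$ is a large power of two. We prove the following statement.

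\begin{proposition}\label{p:core}
There is an integer $d_0$ such that, with ceiling $M$ and $L=M^{d_0}$, we have $\E T(B_L,B_{4L})\to0$ as $M\to\infty$, uniformly in $h$.
\end{proposition}

\subsection{Cut estimates}

The first lemma adapts the bound by non-anticipatory cuts from \cite{AHP}. We use only cuts through sites of bounded height.

\begin{lemma}[Cuts]\label{l:cut}
Let $r\ge M^{3/2}$. Consider a pair on a domain containing $B_{4r}(z)\setminus B_r(z)$, in which the field of $\phi$ is at most $\xi$. For every set $\Sigma$ disjoint from $B_{3r}(z)$,
\[
-\log\bP\big(\Sigma\nconn B_{2r}(z)\big)\le\frac Cr\sum_{x\in B_{3r}(z)\setminus B_{2r}(z)}\bP\big(x\conn\Sigma\text{ outside }B_{2r}(z),\ \phi'_x\le H\big)+\mathcal R,
\]
where $\mathcal R\ge0$ is a random variable with $\E\mathcal R\le1/r$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ and $p$ be as in Corollary~\ref{c:paths}. All edges leaving $B_{2r}(z)$ fail to be open with probability at least $e^{-CMr}$. We take $\mathcal R=C'Mrp$, which covers the case $p>1/2$. Assume now that $p\le1/2$.

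Fix $\phi\in\mathcal G$ and $\phi'$. Call a site of $B_{3r}(z)\setminus B_{2r}(z)$ \emph{cheap} if $\phi\le H$ there. Let $n(y)$ be the least number of cheap sites, other than $y$, on an open path from $\Sigma$ to $y$. Let $V_j=\{y:n(y)\le j\}$, and let $W_j$ be the set of cheap sites with $n(y)=j$. For $j<cr$, the set $V_j$ does not meet $B_{2r}(z)$.

Exploring from $\Sigma$, we find $V_j$ and $W_j$ by examining only the edges with an endpoint in $V_j\setminus W_j$. No examined edge leaving $V_j$ is open. The other edges leaving $V_j$ have an endpoint in $W_j$, so they satisfy $\Delta_e\le2\beta H$. Hence, for $j<cr$,
\[
\bP\big(\Sigma\nconn B_{2r}(z)\big)\ge\bE\big[\one_{\mathcal G}e^{-8\beta H|W_j|}\big].
\]
By Jensen's inequality, minus the logarithm of the right-hand side is at most $2p+16\beta H\,\bE[\one_{\mathcal G}|W_j|]$. The sets $W_j$ are disjoint. For $j<cr$, each of their sites is joined to $\Sigma$ outside $B_{2r}(z)$ and satisfies $\phi'<\phi\le H$. Averaging over $j<cr$ completes the proof.
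\end{proof}

For $x\in B_{3r}\setminus B_{2r}$ we have $B_r(x)\subset B_{4r}\setminus B_r$. Lemma~\ref{l:cut}, (P3) and Lemma~\ref{l:G}(c) therefore give
\begin{equation}\label{e:upper}
\E T(B_r,B_{4r})\le C\tau(r)+1/r\qquad\text{for }r\ge M^{3/2}.
\end{equation}
In the other direction,
\begin{equation}\label{e:lower}
\tau(1024\ell)\le C\,\E T(B_\ell,B_{512\ell}).
\end{equation}
To see this, let $X=\sum_{x\in B_\ell}\xi_x$ and $G=G_{B_{512\ell}}(\xi)$. Lemma~\ref{l:G}(c) gives $\E[XG]\ge c\ell^2m(1024\ell)$. Since $X$ is centered and independent of the field outside $B_\ell$, Lemma~\ref{l:G}(a) gives $\E[XG]\le\E|X|\,\E T(B_\ell,B_{512\ell})$.

Next we show that shifting the two fields apart lowers the surface tension. The idea comes from \cite{DX}, and the integration over the shift comes from \cite{AP}.

\begin{lemma}[Relative shifts]\label{l:shift}
If $r\ge M^2$ is a power of two and $1/r\le t\le1$, then
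\[
\E T(B_r,B_{4r};\xi,\xi+t)+\E T(B_r,B_{4r};\xi-t,\xi)\le\frac C{tr}\,\tau(r/8)+C.
\]
\end{lemma}

\begin{proof}
We treat the first term. Let $u_x$ be the mean of the summand in Lemma~\ref{l:cut} for this pair, with $\Sigma=\partial B_{4r}$. Cover $B_{3r}\setminus B_{2r}$ by boundedly many boxes $Q=B_{r/8}(y)$ centered in it. Each box $Q^+=B_{r/2}(y)$ lies in $B_{4r}\setminus B_r$.

For $0\le s\le t$, the field $\xi+s\one_Q$ lies between $\xi$ and $\xi+t$. By (P2), (P3) and Lemma~\ref{l:G}(c),
\[
\sum_{x\in Q\cap(B_{3r}\setminus B_{2r})}u_x\le C\sum_{x\in Q}\E\big[\xi_xG_{Q^+}(\xi+s\one_Q)\big]=C\frac d{ds}\E G_{Q^+}(\xi+s\one_Q).
\]
Integrate over $s\in[0,t]$. By Lemma~\ref{l:G}(a) and \eqref{e:upper}, the left-hand side is at most
\[
\frac Ct\,\E T(Q,Q^+)\le\frac Ct\big(\tau(r/8)+1\big).
\]
Lemma~\ref{l:cut} now gives the bound. For the second term, use $s\in[-t,0]$.
\end{proof}

\subsection{Arm scales}

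Let $K$ be a power of two with $8K\le M^{1/2}$, and let $\ell\ge M^2$ be a power of two. Set
\[
t=K/\ell,\qquad k=\ell/K,\qquad \mathbf Q_\xi=\bP_{B_{100\ell};\,\xi-t,\,\xi+t}.
\]
Let $\mathcal A$ be the event that there is a nearest-neighbor path in $[-4\ell,4\ell]\times[0,\ell]$, from $[-k,k]\times\{0\}$ to $[-k,k]\times\{\ell\}$, on which $\phi>\phi'$. We call such a path an \emph{arm}. The event $\mathcal A$ is increasing. We call $\ell$ an \emph{arm scale} if
\[
\P\big(\mathbf Q_\xi(\mathcal A)\ge1/2\big)\ge1-1/K,
\]
and a \emph{bridge scale} otherwise. Arms and bridges are borrowed from Russo--Seymour--Welsh theory; see \cite{KST}.

\begin{lemma}\label{l:arm}
There is a constant $C_1$, independent of $K$, such that every arm scale satisfies
\[
\tau(1024\ell)\le C_1+\frac{C_1}K\,\tau(\ell/8).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: A ring of arms.}
Divide the boundary of $[-10\ell,10\ell]^2$ into $80$ segments of length $\ell$, and let $\mathcal P$ be the set of their endpoints. For each segment, take the image of $\mathcal A$ under a lattice symmetry that maps $\{0\}\times[0,\ell]$ onto it. Call these events $\mathcal A_1,\dots,\mathcal A_{80}$. They depend only on the heights in $S=B_{16\ell}\setminus B_{4\ell}$.

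The corresponding images of $B_{100\ell}$ all contain $B_{64\ell}$ and lie in $B_{110\ell}$. By (P3) and (P1), there is an event $\mathcal D$, determined by the field in $B_{110\ell}$, such that $\P(\mathcal D)\ge1-80/K$ and
\begin{equation}\label{e:ring}
\bP_{B_{64\ell};\,\xi-t,\,\xi+t}\Big(\bigcap_i\mathcal A_i\Big)\ge2^{-80}\qquad\text{on }\mathcal D.
\end{equation}

\emph{Step 2: Exchanging the two surfaces.}
Let $U=B_{64\ell}\setminus B_\ell$, and let $(\phi,\phi')$ have law $\bP=\bP_{U;\xi,\xi}$. Let $\mathcal B$ be the event that the reversed pair $(\phi',\phi)$ belongs to $\bigcap_i\mathcal A_i$. Thus $\phi'>\phi$ on the $80$ arms, and $\mathcal B$ is decreasing.

We apply Lemma~\ref{l:comp}(a) twice to \eqref{e:ring}. The event there is increasing in the first configuration, whose field is $\xi-t\le\xi$. We may replace that configuration by $\phi'$ at the cost of a factor $e^{T(S,U;\xi-t,\xi)}$. The event is decreasing in the second configuration, whose field is $\xi+t\ge\xi$. We may replace that one by $\phi$ at the cost of a factor $e^{T(S,U;\xi,\xi+t)}$. Hence, on $\mathcal D$,
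\[
-\log\bP(\mathcal B)\le80\log2+T(S,U;\xi-t,\xi)+T(S,U;\xi,\xi+t).
\]
The set $U\setminus S$ consists of the two annuli $B_{4r}\setminus B_r$ with $r\in\{\ell,16\ell\}$, and each tension is the sum of their two contributions. By Lemma~\ref{l:shift} and \eqref{e:triv}, the right-hand side has mean at most $C+C\tau(\ell/8)/K$.

\emph{Step 3: Closing the gaps.}
On $\mathcal B$, the arms and the boxes $B_k(y)$, $y\in\mathcal P$, together contain a circuit around $B_\ell$. An open path cannot meet an arm. So an open path from $\partial B_{64\ell}$ to $B_\ell$ must meet one of the boxes. By (P1),
\[
T(B_\ell,B_{64\ell})\le-\log\bP(\mathcal B)-\sum_{y\in\mathcal P}\log\bP\big(\partial B_{64\ell}\nconn B_k(y)\big).
\]
Apply Lemma~\ref{l:cut} with $r=k/2$ to each term of the sum. Every site $x$ that appears satisfies $B_\ell(x)\subset U$. By (P3) and Lemma~\ref{l:G}(c), each term contributes at most $Ck\,m(\ell)+1=C\tau(\ell)/K+1$ to the mean. Therefore
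\[
\E\big[T(B_\ell,B_{64\ell})\one_{\mathcal D}\big]\le C+\frac CK\,\tau(\ell/8).
\]

\emph{Step 4: The exceptional environments.}
We have
\[
T(B_\ell,B_{512\ell})\le T(B_\ell,B_{64\ell})\one_{\mathcal D}+T(B_{128\ell},B_{512\ell})\one_{\mathcal D^c}.
\]
The last tension is independent of $\mathcal D$. By \eqref{e:upper} and \eqref{e:triv}, the last term has mean at most $C(\tau(\ell/8)+1)/K$. We conclude by \eqref{e:lower}.
\end{proof}

\subsection{Bridge scales}

\begin{lemma}\label{l:bridge}
There is $R=R(K)$ with the following property. Let $\ell$ be a bridge scale and let $W=1024\ell$. Then there are random fields $\zeta^-\le\zeta^+$ on $B_{2W}\setminus B_W$, whose laws have densities of $L^2$ norm at most $R$, such that almost surely
\[
T(B_W,B_{2W};\zeta^-,\zeta^+)\le R.
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $K$. A \emph{dual path} is a sequence of sites with $\phi\le\phi'$ in which consecutive sites are at distance one, diagonal steps being allowed. We regard it as a curve in the plane. A nearest-neighbor path that meets this curve shares a site with it. Hence an open path cannot meet a dual path.

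\emph{Step 1: Choosing a bridge.}
If $\mathcal A$ fails, planar duality gives a dual path in $[-4\ell,4\ell]\times[0,\ell]$ from a boundary site of abscissa at most $-k$ to a boundary site of abscissa at least $k$. Divide $[-4\ell,-k]$ and $[k,4\ell]$ into intervals of length $k/4$. Then $\mathcal A^c$ is covered by boundedly many decreasing events of the following three kinds.
\begin{itemize}
\item[(0)] A dual path crosses $[0,4\ell]\times[0,\ell]$, or its mirror image, in the long direction. This covers the case of an endpoint on a vertical side.
\item[(1)] A dual path in the rectangle has both ends on the same given horizontal side, with abscissas in given intervals $J\subset[-4\ell,-k]$ and $J'\subset[k,4\ell]$.
\item[(2)] The same as (1), with the ends on given opposite horizontal sides.
\end{itemize}
Since $\ell$ is a bridge scale, one of these events, say $\mathcal E$, satisfies
\begin{equation}\label{e:likely}
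\P\big(\mathbf Q_\xi(\mathcal E)\ge\delta\big)\ge\delta
\end{equation}
for some $\delta=\delta(K)>0$.

\emph{Step 2: Gluing.}
We claim that boundedly many images of $\mathcal E$ under lattice symmetries force a union of dual paths that crosses a $4\ell\times\ell$ rectangle in the long direction. This is the gluing used in \cite[Lemma~1]{KST}. In case (0) there is nothing to prove.

In case (1), take horizontal translates by multiples of $k/2$. The endpoints of two consecutive paths alternate on one side of the strip $\R\times[0,\ell]$, so the paths intersect.

In case (2), take the same translates and also their reflections in the line $\R\times\{\ell/2\}$. Consider a translate and a reflected translate whose shifts differ by at most $k/2$. Their endpoints are in opposite orders on the two sides of the strip, so the paths intersect.

In cases (1) and (2) we thus obtain a connected chain of any prescribed length, which proves the claim.

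Now place overlapping horizontal and vertical rectangles along the boundary of the square $[-3W/2,3W/2]^2$, in the usual way, so that their long crossings form a circuit. We obtain images $\mathcal E_1,\dots,\mathcal E_n$ of $\mathcal E$, with $n\le n(K)$, such that
\[
\bigcap_i\mathcal E_i\subset\{B_W\nconn\partial B_{2W}\}.
\]
The corresponding images $\Lambda_i$ of $B_{100\ell}$ lie in $V=B_{2W}\setminus B_W$.

\emph{Step 3: Realizing all the events.}
Let $\mathcal D_i$ be the set of $\zeta\in\R^V$ with $\bP_{\Lambda_i;\zeta-t,\zeta+t}(\mathcal E_i)\ge\delta$. By \eqref{e:likely}, it has Gaussian measure at least $\delta$. Take $\zeta^i\in\mathcal D_i$ from Lemma~\ref{l:env} and set
\[
\zeta^-=\min_i\zeta^i-t,\qquad\zeta^+=\max_i\zeta^i+t.
\]
The events $\mathcal E_i$ are decreasing. By (P2) and (P3), each has probability at least $\delta$ under $\bP_{V;\zeta^-,\zeta^+}$. By (P1), the surface tension is at most $n\log(1/\delta)$.

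Finally, shifting a law with bounded density by $\pm t$ gives a density of $L^2$ norm at most $Ce^{t^2|V|/2}$. This is bounded, since $t^2|V|\le CK^2$.
\end{proof}

\subsection{Comparison across scales}

\begin{lemma}\label{l:double}
There is $n_0$ such that the following holds for every $\tau_0>0$ and all $M\ge M_0(\tau_0)$. If $L\ge2^{n_0}M^2$ is a power of two and $\tau(L)\ge\tau_0$, then $\tau(r)>2\tau(L)$ for some power of two $r\in[2^{-n_0}L,L)$.
\end{lemma}

\begin{proof}
The integer $n_0\ge9$ will be chosen below. Suppose that
\begin{equation}\label{e:reg}
\tau(r)\le2\tau(L)\qquad\text{for all powers of two }r\in[2^{-n_0}L,L].
\end{equation}
Let $\Lambda=B_{L/8}$ and $w_0=L/32$. Let $f$ be obtained from $G_\Lambda$ by integrating out the field outside $Q_0=[0,w_0)^2$. By Lemma~\ref{l:G}(c), condition \eqref{e:chaos} holds with $a=c\,m(L)$. By Lemma~\ref{l:G}(a), \eqref{e:upper} and \eqref{e:reg}, the oscillation of $f$ is at most
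\[
\E T(B_{L/32},\Lambda)\le C\tau(L)+32/L.
\]
For $M\ge M_0(\tau_0)$ we have $32/L\le\tau(L)$. Hence
\begin{equation}\label{e:var}
\Var f\le(Aw_0a)^2
\end{equation}
for a constant $A\ge1$ that does not depend on $\tau_0$ or $n_0$.

We contradict \eqref{e:var} by finding many saturated scales. A dyadic square of side $w=16r$ will be written $Q=z+[-8r,8r)^2$, and we always take $D=z+[0,r)^2\subset B_r(z)$.

\emph{Case 1: $\tau(L)\ge\tau_1$, for a large constant $\tau_1$.}
Let $b=2^{13}$ and fix a power of two $K\ge2C_1b^3$. Let $R=R(K)\ge1$ be given by Lemma~\ref{l:bridge}, and set $n=\max\{5,2n_*(A,R)\}$. We require $n_0\ge13n$. Set $L_j=b^{-j}L$.

By \eqref{e:triv}, we have $\tau(L_j)\le b\,\tau(L_{j+1})$ and $\tau(L_j)\ge b^{-n}\tau_1$ for $j\le n$. Take $\tau_1\ge2C_1b^{n+3}$. If $0\le j<n$ and $L_j/1024$ is an arm scale, Lemma~\ref{l:arm} then gives
\[
\tau(L_j)\le b^{-3}\tau(L_{j+1}).
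\]
If there are $n'$ such indices $j$, then \eqref{e:reg} gives $\tau(L)\le b^{n-4n'}\cdot2\tau(L)$. Thus $4n'\le n$. It follows that $L_j/1024$ is a bridge scale for at least $n/2$ indices $1\le j<n$.

Fix such a $j$. Let $r=L_j$, and let $Q$ be a dyadic square of side $w=16r\le w_0$. Translate the fields $\zeta^\pm$ of Lemma~\ref{l:bridge} to $B_{2r}(z)\setminus B_r(z)$. Let $\pi^\pm$ be their laws, completed by independent standard Gaussian variables on the rest of $Q\setminus D$. Lemma~\ref{l:G}(b), with $S=B_r(z)$ and $U=B_{2r}(z)$, gives \eqref{e:sat} with $R$ in place of $Rwa$. Moreover $wa\ge cb^{-n}\tau_1\ge1$ if $\tau_1$ is large. So at least $n/2$ scales are $R$-saturated, and Lemma~\ref{l:gain} contradicts \eqref{e:var}. This fixes $\tau_1$.

\emph{Case 2: $\tau_0\le\tau(L)\le\tau_1$.}
Let $r\in[2^{-n_0}L,2^{-9}L]$ be a power of two, and let $Q$ have side $w=16r$. By \eqref{e:upper} and \eqref{e:reg}, there is $R_0=R_0(\tau_1)$ such that the event
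\[
\mathcal T=\{T(B_r(z),B_{4r}(z))\le R_0\}
\]
has probability at least $1/2$. Let $\pi^+=\pi^-$ be the Gaussian measure on $\R^{Q\setminus D}$ conditioned on $\mathcal T$.

Apply Lemma~\ref{l:cut}, with radius $2r$ and $\Sigma=\partial\Lambda$, to the extremal pair on $\Lambda\setminus B_r(z)$. This gives
\[
T(B_r(z),\Lambda)\le\frac Cr\sum_{x\in B_{6r}(z)\setminus B_{4r}(z)}\bP_{\Lambda\setminus B_r(z);\xi,\xi}(\mathcal F_x)+\mathcal R,
\]
where $\mathcal F_x=\{x\conn\partial\Lambda\text{ outside }B_{4r}(z),\ \phi'_x\le H\}$. The conditional probability of $\mathcal F_x$ given $(\phi,\phi')$ depends only on the heights outside $B_{4r}(z)$. It increases with $\phi$ and decreases with $\phi'$. Applying Lemma~\ref{l:comp}(b) to each configuration, we get
\[
\bP_{\Lambda\setminus B_r(z);\xi,\xi}(\mathcal F_x)\le e^{2R_0}\,\bP_{\Lambda;\xi,\xi}(\mathcal F_x)\qquad\text{on }\mathcal T.
\]
Since $B_{L/16}(x)\subset\Lambda$, the last probability has mean at most $Cm(L/16)$, which is at most $32Cm(L)$ by \eqref{e:reg}. For $M\ge M_0(\tau_0)$ we also have $\E\mathcal R\le2^{-n_0}\tau_0\le r\,m(L)$. Therefore
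\[
\E\big[T(B_r(z),\Lambda)\,\big|\,\mathcal T\big]\le R'wa,
\]
where $R'\ge2$ does not depend on $n_0$. By Lemma~\ref{l:G}(a), the scale $w$ is $R'$-saturated. If $n_0\ge n_*(A,R')+9$, Lemma~\ref{l:gain} again contradicts \eqref{e:var}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:core}]
Let $d_0=3n_0+2$ and $L=M^{d_0}$. Suppose that $\tau(L)\ge\tau_0$ and $M\ge M_0(\tau_0)$. Apply Lemma~\ref{l:double} repeatedly, until the scale $r$ reached is smaller than $2^{n_0}M^2$. This takes at least $3\log_2M-1$ steps, and each step at least doubles $\tau$. By \eqref{e:triv},
\[
\tau_0M^3/2\le\tau(r)\le r<2^{n_0}M^2,
\]
which is impossible for large $M$. Hence $\tau(M^{d_0})\to0$, and \eqref{e:upper} completes the proof.
\end{proof}

\section{Removal of the ceiling and completion of the proof}\label{s:end}

\subsection{Exponential decay of connections}

We now return to the model without a ceiling. The two configurations of a pair may live on different boxes, and edges are then considered in the smaller box.

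\begin{proposition}\label{p:exp}
Let $\phi\sim\mu^\psi_{B_N}$ and $\phi'\sim\mu^{\psi'}_{B_{N'}}$ have the same field $\xi$, and let $N_*=\min\{N,N'\}$. For $x\in B_{N_*/4}$ and $1\le r\le N_*/8$,
\[
\E\sup_{\psi,\psi'}\bP\big(x\conn\partial B_r(x)\big)\le Ce^{-cr},
\]
where the supremum is over the boundary conditions for which $B_N$ and $B_{N'}$ are low. By symmetry, the same bound holds for reverse-open paths.
\end{proposition}

\begin{proof}
Let $\gamma=484(C_0+122)$. By Proposition~\ref{p:core}, we can fix $M$ and $L=M^{d_0}$ so that Lemma~\ref{l:marked} applies with $\rho=L$, and
\[
r_0^3\le\log^3L\le M,\qquad\E T(B_L,B_{4L})\le e^{-242(C_0+2)}.
\]
We may assume that $r\ge100L$. By Proposition~\ref{p:defect}, we may discard the events that $B_N$ is a defect for $\phi$ or that $B_{N'}$ is a defect for $\phi'$. By Lemma~\ref{l:descent}, each configuration is then at most $M$ at every site of $B_{N_*/2}$ whose $L$-block is not marked for it.

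An open path from $x$ to $\partial B_r(x)$ meets every block of a connected family of $n=\lfloor r/L\rfloor$ blocks that contains the block of $x$. There are at most $e^{C_0n}$ such families, and we fix one. For each of its blocks, with lower left corner $z$, the event
\[
\mathcal C_z=\{B_L(z)\conn\partial B_{4L}(z)\}
\]
occurs, and $B_{5L}(z)\subset B_{N_*/2}$. Call the block \emph{high} if $\phi$ or $\phi'$ exceeds $M$ somewhere in $B_{5L}(z)$.

Suppose that at least $n/2$ blocks of the family are high. The boxes $B_{5L}(z)$ meet at most $121n$ blocks in total, and each block meets at most $121$ of these boxes. So, for one of the two configurations, at least $n/484$ of those blocks are marked. By Lemma~\ref{l:marked}, this has mean probability at most $2e^{-(C_0+1)n}$.

Otherwise there are at least $n/242$ blocks that are not high and whose boxes $B_{5L}(z)$ are disjoint. There are at most $2^n$ ways to choose them. Condition on these blocks not being high, and on the heights outside their annuli $B_{4L}(z)\setminus B_L(z)$. In the annuli we then have independent pairs with ceiling $M$. By (P3), the probability that all their events $\mathcal C_z$ occur is at most
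\[
\prod_z\big(1-e^{-T(B_L(z),B_{4L}(z))}\big)\le\prod_zT(B_L(z),B_{4L}(z)).
\]
The factors are independent, so the product has mean at most $e^{-(C_0+2)n}$.

None of these bounds depends on $\psi$ or $\psi'$. Summing over the choices gives $Ce^{-n}$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{Step 1: Existence.}
The measures $\mu^0_\Lambda$ increase stochastically with $\Lambda$. For $y\in B_{N/2}$ and $r_0\le r_1\le N/4$, Proposition~\ref{p:defect} and Lemma~\ref{l:descent} give
\[
\E\mu^0_{B_N}(\phi_y>r_1^3)\le Ce^{-cr_1^2}.
\]
Hence the monotone limit $\mu_h$ is almost surely a Gibbs state. It is translation covariant, and $\E\mu_h(\phi_0^2)<\infty$. The quantities $\E\mu_h\big[(N^{-2}\sum_{\partial B_N}\phi)^2\big]$ are therefore summable in $N$. So $\mu_h$ is almost surely sublinear.

\emph{Step 2: Uniqueness.}
Let $f$ be as in \eqref{e:mix}, let $\sum_{\partial B_N}\psi\le\kappa N^2$, and let $N'>N$. Take a pair with marginals $\mu^\psi_{B_N}$ and $\mu^0_{B_{N'}}$, condition on the second configuration outside $B_N$, and apply Lemma~\ref{l:swap}. The clusters that do not meet $\partial B_N$ have symmetric signs. Hence
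\[
\big|\mu^\psi_{B_N}(f)-\mu^0_{B_{N'}}(f)\big|\le2\,\bP(\text{some cluster meets both }B_{N/4}\text{ and }\partial B_N).
\]
Proposition~\ref{p:exp}, a union bound and Fatou's lemma as $N'\to\infty$ give \eqref{e:mix}.

By the Borel--Cantelli lemma, almost surely the supremum in \eqref{e:mix} tends to zero whenever $f$ is the indicator of a finite pattern of heights. A sublinear Gibbs state is a mixture of the measures $\mu^\psi_{B_N}$ in which the boundary conditions allowed in \eqref{e:mix} have total weight tending to one. It therefore equals $\mu_h$.

\emph{Step 3: Correlations.}
Take a pair with both marginals equal to $\mu^0_{B_N}$. The covariance of $f$ and $f'$ equals
\[
\tfrac12\bE\big[(f(\phi)-f(\phi'))(f'(\phi)-f'(\phi'))\big].
\]
Condition as in Lemma~\ref{l:swap}. If no cluster meets both $S$ and $S'$, the two factors are independent and centered. Thus, for $S\subset B_{N/4}$ and $S'\subset B_N$, Proposition~\ref{p:exp} gives
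\begin{equation}\label{e:covN}
\E\big|\mu^0_{B_N}(ff')-\mu^0_{B_N}(f)\mu^0_{B_N}(f')\big|\le C|S|e^{-c\min\{\dist(S,S'),N/8\}}.
\end{equation}
Letting $N\to\infty$ proves \eqref{e:cov}.

\emph{Step 4: Smoothness.}
We use the cumulant argument of \cite{DKP,GT}. Let $|f|\le1$ depend only on the heights in $B_s$. Set $u_N(h)=\E\mu^0_{B_N}(f)$ and $\delta_y=\one_{\{\phi_y=0\}}$. For $k\ge1$,
\[
u_N^{(k)}(h)=\sum_{y_1,\dots,y_k\in B_N}\E\langle f;\delta_{y_1};\dots;\delta_{y_k}\rangle,
\]
where the bracket is the joint cumulant under $\mu^0_{B_N}$.

Let $d=\min\{\max_i|y_i|,N/4\}$. If $d>s$, the interval $(s,d)$ contains an open interval of length $(d-s)/(k+1)$ that contains no $|y_i|$. This interval splits the $k+1$ variables into a nonempty inner group and a nonempty outer group. The cumulant is a polynomial in the joint moments, and it vanishes when these moments factorize between the two groups. Hence \eqref{e:covN} gives
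\[
\E\big|\langle f;\delta_{y_1};\dots;\delta_{y_k}\rangle\big|\le C_{k,s}\,e^{-cd/(k+1)}.
\]
This bound also holds trivially when $d\le s$. Its sum over $y_1,\dots,y_k$ is bounded uniformly in $N$ and $h$. Since $u_N(h)\to\E\mu_h(f)$, the Arzel\`a--Ascoli theorem shows that the limit is $C^\infty$.

Finally, the derivative of $|B_N|^{-1}\E\log Z^0_{B_N}$ is the average of $\E\mu^0_{B_N}(\delta_x)$ over $x\in B_N$. For $x\in B_{N-r}$, this quantity lies between $\E\mu_h(\delta_0)$ and $\E\mu^0_{B_r}(\delta_0)$. So the average converges to $\E\mu_h(\delta_0)$. Integrating in $h$ gives $\partial_hF=\E\mu_h(\delta_0)$, and $F$ is $C^\infty$ on $(h_c,\infty)$.
\end{proof}

\appendix

\section{The probability of a defect}\label{a:height}

In this appendix there is no ceiling, and we write $\overline F=\overline F(h)>0$. We first show that avoiding the wall has a cost proportional to the volume, for sets of any shape.

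\begin{lemma}\label{l:deficit}
For all finite $U\subset\Lambda$, we have $\E\log\mu^0_\Lambda(\phi>0\text{ on }U)\le-\overline F\,|U|$.
\end{lemma}

\begin{proof}
Order $\Z^2$ lexicographically and set
\[
q^\Lambda_x=\mu^0_\Lambda\big(\phi_x>0\ \big|\ \phi_y>0\text{ for all }y\in\Lambda\text{ with }y<x\big).
\]
By monotonicity, $q_x^\Lambda$ increases with $\Lambda$ to a stationary limit $q_x$. Also $-\log q^\Lambda_x\le-\log q_x^{\{x\}}\le C+|h_x|$. By monotone convergence,
\[
\E\log q_0=\lim_{N\to\infty}\frac1{|B_N|}\sum_{x\in B_N}\E\log q^{B_N}_x
=\lim_{N\to\infty}\frac{\E\log\mu^0_{B_N}(\phi>0\text{ on }B_N)}{|B_N|}.
\]
The last probability is at most $\mathcal Z_{B_N,\beta}/Z^0_{B_N}$. Hence $\E\log q_0\le-\overline F$.

Now expand $\mu^0_\Lambda(\phi>0\text{ on }U)$ as a product of conditional probabilities, in the same order. By the FKG inequality, the factor of $x$ is at most $q^\Lambda_x\le q_x$.
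\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:defect}]
Let $B=B_r$, $n=|B|$, $\mu=\mu^0_B$ and $\cH=\cH^0_B$. Let $\theta\in(0,1)$ be small. We show that a total height of order $\theta^{3/2}r^3$ has a cost of order $\theta r^2$. The constants $c_1,C_2,C_3,C_4$ below do not depend on $\theta$.

We use the following bound twice: the sum of $e^{-\beta\cH(\phi)/2}$ over all integer configurations vanishing outside a set $S\subset B$ is at most $C^{|S|}$. It holds because such a configuration is determined by its gradients on the edges joining the sites of $S$ to their left neighbors.

\emph{Step 1: Most blocks contain a contact.}
Partition $B$ into rectangular blocks with sides between $s$ and $2s$. For a union $U$ of blocks, let $X_U=\log\mu(\phi>0\text{ on }U)$. This is a $1$-Lipschitz function of each $h_x$. Its martingale increments are thus bounded by $|h_x|+\E|h_x|$, which has finite exponential moments. Hence
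\[
\P\big(X_U>\E X_U+\theta\overline Fn/2\big)\le e^{-c_\theta n},
\]
where $c_\theta>0$ does not depend on $s$.

There are at most $2^{n/s^2}$ sets $U$. Choose $s=s(\theta)$ so that this number is at most $e^{c_\theta n/2}$ and at most $e^{\theta\overline Fn/4}$. By Lemma~\ref{l:deficit}, outside a set of environments of probability $e^{-c_\theta n/2}$,
\[
\mu(\text{the blocks without a contact cover at least }\theta n\text{ sites})\le e^{-\theta\overline Fn/4}.
\]

\emph{Step 2: Most heights are bounded.}
Outside a set of environments of probability $e^{-n}$, we have $\sum_B|h_x|\le Cn$. Then $\mu(e^{\beta\cH/2})\le e^{C'n}$, so $\mu(\cH>C_2n)\le e^{-n}$. A block that contains both a contact and a height at least $j$ contributes at least $j$ to $\cH$. Choose $j=\lceil4C_2s^2/\theta\rceil$. Outside the exceptional events, the set $\{\phi\ge j\}$ has at most $2\theta n$ sites.

\emph{Step 3: The upper part of the surface.}
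Let $\phi^\uparrow=(\phi-j)_+$. We have $\cH(\phi)=\cH(\phi\wedge j)+\cH(\phi^\uparrow)$. Given $\phi\wedge j$, the law of $\phi^\uparrow$ is therefore proportional to $e^{-\beta\cH(\phi^\uparrow)}$ on the nonnegative configurations vanishing outside $\{\phi\ge j\}$. If this set has at most $2\theta n$ sites, the conditional mean of $e^{\beta\cH(\phi^\uparrow)/2}$ is at most $C^{2\theta n}$. So $\cH(\phi^\uparrow)\le C_3\theta n$, except with probability $e^{-\theta n}$.

A finite set $S\subset\Z^2$ has at least $4\sqrt{|S|}$ boundary edges. Applying this to the level sets of $\phi^\uparrow$ gives
\[
\sum_B\phi^\uparrow=\sum_{i\ge1}|\{\phi^\uparrow\ge i\}|\le\tfrac14\sqrt{2\theta n}\,\cH(\phi^\uparrow).
\]
Altogether, outside the exceptional environments,
\[
\mu\Big(\sum_B\phi>jn+C_4\theta^{3/2}r^3\Big)\le3e^{-4c_1\theta r^2},
\]
where $c_1>0$ is a lower bound for $\min\{1,\overline F/4\}$ on our interval of values of $h$.

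\emph{Step 4: Boundary conditions.}
Set $\kappa=c_1\theta/\beta$. Choose $\theta$ so small that $\kappa<1$ and $C_4\theta^{3/2}\le\kappa/200$. For large $r$ we also have $jn\le\kappa r^3/200$. If $\sum_{\partial B}\psi\le\kappa r^2$, then $|\cH^\psi_B-\cH|\le\kappa r^2$, and so $\mu^\psi_B\le e^{2c_1\theta r^2}\mu$. Hence $p_B\le3e^{-2c_1\theta r^2}$ outside the exceptional environments. Taking the mean proves the proposition.
\end{proof}

\section{Proofs of the Gaussian lemmas}\label{a:gauss}

\begin{proof}[Proof of Lemma~\ref{l:env}]
We use the sequential quantile coupling, as in the proof of Talagrand's transportation inequality \cite{Tal}. Let $\nu_i$ be the Gaussian measure conditioned on $\mathcal D_i$. Its relative entropy is at most $\log(1/\delta)$. Order $V$, and let $(U_x)$ be independent uniform variables. Define $\zeta^i_x$ as the $U_x$-quantile of the conditional law of the coordinate $x$ under $\nu_i$, given the earlier coordinates of $\zeta^i$. Then $\zeta^i$ has law $\nu_i$.

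Condition on $(U_y)_{y<x}$. The distribution function of $\max_i\zeta^i_x$ is the minimum of those of the $\zeta^i_x$. Its density is thus equal, at almost every point, to one of theirs. Relative entropy is the integral of the nonnegative function $u\log u-u+1$ of the density. So the conditional relative entropy of $\max_i\zeta^i_x$ is at most the sum of those of the $\zeta^i_x$.

By the chain rule and the convexity of relative entropy, the law of $\max_i\zeta^i$ has relative entropy at most $\eta=n\log(1/\delta)$. The same holds for the minimum.

If a law has density $\varrho$ and relative entropy at most $\eta$, then $(\log\varrho)_+$ has mean at most $\eta+1$ under that law. So the law gives mass at most $1/4$ to $\{\varrho>e^{4(\eta+1)}\}$. Condition the coupling on the event that neither the maximum nor the minimum lies in its exceptional set. This event has probability at least $1/2$, and after conditioning both densities are at most $2e^{4(\eta+1)}$.
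\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:gain}]
We may assume that $\E f=0$. Suppose that $\Var f\le(Aw_0a)^2$. Let $\mathcal V(w)=\sum_Q\|f_Q\|_2^2$, where the sum is over the dyadic squares of side $w$. By orthogonality, $\mathcal V$ is non-decreasing and at most $\Var f$. Set
\[
\Theta=128\big(R+1+2A(2R+1)\big),
\]
and let $N\ge\max\{16,\Theta\}$ be a power of two, to be chosen in terms of $\Theta$.

Let $w\ge N$ be $R$-saturated. At least half of the squares $Q$ of side $w$ satisfy $\|f_Q\|_2\le2Awa$. Fix one of them, and write the orthogonal decomposition
\[
f_Q=\sum_{Q'\subset Q}f_{Q'}+e_Q,
\]
where $Q'$ runs over the dyadic squares of side $w/N$.

Let $\sigma_\pm$ be the Gaussian measure on $\R^D$ with every coordinate shifted by $\pm\Theta/w$. Its density has $L^2$ norm at most $e^{\Theta^2}$. Integrate \eqref{e:sat} with $\zeta\sim\sigma_+$ and $\zeta'\sim\sigma_-$. The Cauchy--Schwarz inequality, applied to $\sum_{Q'\not\subset D}f_{Q'}$ and to $e_Q$, gives
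\begin{equation}\label{e:gain1}
\sum_{Q'\subset D}\big(\sigma_+(f_{Q'})-\sigma_-(f_{Q'})\big)\le Rwa+2R\|f_Q\|_2+2Re^{\Theta^2}\|e_Q\|_2.
\end{equation}

On one square $Q'$, the difference of the densities of $\sigma_+$ and $\sigma_-$ equals $2(\Theta/w)\sum_{x\in Q'}\xi_x$, up to an error of $L^2$ norm at most $C(\Theta/N)^3$. Also $\sum_{Q'}\|f_{Q'}\|_2\le N\|f_Q\|_2$. By \eqref{e:chaos}, the left-hand side of \eqref{e:gain1} is therefore at least
\[
\frac{\Theta wa}{128}-\frac{C\Theta^3}{N^2}\|f_Q\|_2.
\]
Choose $N$ with $N^2\ge C\Theta^3$. The definition of $\Theta$ then gives $2Re^{\Theta^2}\|e_Q\|_2\ge wa$. Summing over $Q$,
\[
\mathcal V(w)-\mathcal V(w/N)=\sum_Q\|e_Q\|_2^2\ge\frac{(w_0a)^2}{8R^2e^{2\Theta^2}}.
\]

Among $n_*$ saturated scales we can select at least $n_*/\log_2N-1$ that are at least $N$ and whose intervals $(w/N,w]$ are disjoint. If $n_*$ is large in terms of $A$ and $R$, the corresponding increments of $\mathcal V$ sum to more than $(Aw_0a)^2$. This is a contradiction.
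\end{proof}

\end{document}
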